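\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcounter{theo}
\newcounter{rema}
\newenvironment{stat}[1]{\refstepcounter{theo}\par\medskip\noindent{\it #1 \thetheo:} }{\par\medskip}
\newenvironment{rem}{\refstepcounter{rema}\par\medskip\noindent{\it Remark \therema:} }{\par\medskip}
\newenvironment{prf}{\noindent{\it Proof:} }{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Cp}{\mathbb C_+}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\bx}{{\bf x}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\parindent=0pt
{\large\bf On the Wick rotation of Euclidean states without moment conditions}
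\bigskip\bigskip

{\small We Wick rotate the generating function of a Euclidean state instead of its Green's functions. For every Euclidean invariant, reflection positive state without contact terms, this function is holomorphic and bounded by 1 in the complexified time scale. Its boundary values are vacuum expectations of causal, Poincar\'e covariant contractions $T\exp i\phi(f)$, defined for almost all sources. They determine the state and generate a Haag--Kastler net with the Reeh--Schlieder property. No moments, growth bounds or sharp-time fields are assumed. In particular, a locally integrable two-point function suffices. Conversely, a state whose propagator violates K\"all\'en--Lehmann positivity has no Wick rotation of this kind.}
}

\bigskip\bigskip

The passage from a Euclidean field to the Minkowski space is usually made one Green's function at a time, and it then requires estimates on all these functions. We show that it can be made on the generating function, where no such estimate is needed.

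We consider a real scalar field on $\R^d$, $d\geq2$, with points $x=(t,\bx)$. A Euclidean state is given by a generating function
\[
Z(f)=\E\,e^{i\phi(f)},
\]
where $\E$ is the expectation in a probability measure on real tempered distributions. If the moments exist, they form a state of the Borchers algebra.

Sardanashvily \cite{sard} proposed to obtain the causal (time-ordered) Green's functions from such a state by a Laplace transformation, and to regard a failure of this operation as a model of confinement. His condition is that a tempered distribution in the Euclidean energy splits into two parts supported in the closed half-lines. This always holds: write the distribution as a higher derivative of a polynomially bounded continuous function, and cut that function at $0$. Moreover, the proposed transform takes $(q^2+m^2)^{-1}$ to a positive function of time, and not to a multiple of $e^{-im|t|}$. So the question of which Euclidean states have a causal Minkowski counterpart needs a different answer.

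The rigorous answers known to us assume much more than reflection positivity. Osterwalder and Schrader \cite{os} obtain Wightman functions, and Eckmann and Epstein \cite{ee} obtain time-ordered products, under growth or continuity conditions on the correlation functions of all orders. The approach through generating functions \cite{fr,df,gj} uses regularity bounds, such as bounds on exponential moments. Nelson \cite{nel73} and Hegerfeldt \cite{heg} assume sharp-time fields and a domain condition. Schlingemann \cite{schl} obtains a local net without moments, but he needs sharp-time observables and names this as a drawback.

Our assumptions are the following. A {\it source} is a real bounded measurable function of compact support. We write $f_n\wto f$ if the sources $f_n$ are uniformly bounded, have supports in one compact set, and converge to $f$ as distributions. Let $\theta$ be the reflection $t\mapsto-t$.
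\begin{itemize}
\item[(E)] $Z$ is invariant under Euclidean motions, including $\theta$.
\item[(R)] $\sum\bar c_jc_kZ(f_k-\theta f_j)\geq0$ for all complex $c_j$ and all smooth sources $f_j$ supported in $t<0$.
\item[(C)] $Z(f_n)\to1$ whenever the $f_n$ are smooth sources and $f_n\wto0$.
\end{itemize}
Condition (C) is what we mean by the absence of contact terms. It holds if the two-point function is locally integrable, since then $\E\,\phi(f_n)^2\to0$.

Under these assumptions we construct the Wick rotation of $Z$ (Theorem \ref{hol}). We prove that it is causal and Poincar\'e covariant (Theorem \ref{cov}) and that it generates a local net (Theorem \ref{net}). Theorem \ref{conv} is a converse, and the Appendix relates the construction to Green's functions. The real-time operators are obtained for almost all sources, and they are contractions. We do not claim that they exist for every source or that they are always unitary.

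\begin{rem}
Let $C$ be the covariance with kernel $(p^2+1)^{-1/4}$ in momentum space. The mixture of Gaussian states $Z(f)=\exp(-C(f,f)^{1/2})$ satisfies (E), (R) and (C) in any dimension. It has neither a first moment nor sharp-time fields. In $d=2$, the Wick exponential $:\!e^{a\varphi}\!:$ of the massive free field with $2\pi\leq a^2<4\pi$ satisfies the three conditions and has no fourth moment.

Condition (C) cannot simply be dropped. Since $\max(1-|u|,0)$ is a characteristic function, $Z(f)=\exp(-\int\min(|f|,1))$ defines a compound Poisson noise, which obeys (E) and (R). With $f_\la$ as in (\ref{fl}) below, $Z(f_\la)=\exp(-\int\min(|f|,\la))$. For $f\neq0$, this is not analytic in $\la>0$.
\end{rem}

The use of a product formula together with the theorems of Vitali and Fatou comes from Nelson's construction of the Feynman integral by continuation in the mass \cite{nel64}. His product formula needs a sharp-time potential. We replace it by compressing slices of the source. Continuation in the time scale, or lapse, is also a familiar idea \cite{ks,bn}. A Poincar\'e representation on the Osterwalder--Schrader space was constructed in \cite{fos,kl}. We build it directly because we need its action on the real-time operators.

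\bigskip\bigskip

We first recall the Osterwalder--Schrader construction \cite{os,gj}. Conditions (E), (R) and (C) are assumed up to and including Theorem \ref{net}.

By (C), $\phi(f_n)$ is a Cauchy sequence in probability whenever smooth $f_n\wto f$. Hence $\phi$ extends linearly to all sources, and
\begin{equation}\label{cont}
f_n\wto f\quad\Longrightarrow\quad\phi(f_n)\to\phi(f)\ \mbox{ in probability}.
\end{equation}
We say that $f$ lies in an interval $I$ if $\supp f\subset I\times\R^{d-1}$. Let $\Sigma_I$ be the $\sigma$-algebra generated by the corresponding $\phi(f)$. Let $T_s$ and $\Theta$ be the time translation and the time reflection of random variables.

By (R), the form $\E(\overline{\Theta F}F')$ is positive on $L^2(\Sigma_{(-\infty,0]})$. It defines a separable Hilbert space $\cH$. The class of $F$ is denoted by $F^\wedge$, and $\Omega=1^\wedge$. We have $\|F^\wedge\|\leq\|F\|_{L^2}$. The vectors $(e^{i\phi(f)})^\wedge$ with $f$ in $(-\infty,0]$ are total.

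If $V$ is $\Sigma_{[a,b]}$-measurable and $|V|\leq1$, put
\[
[V]_{a,b}\,F^\wedge=\big(T_{-b}(V\,T_aF)\big)^\wedge .
\]
This is a well-defined contraction with adjoint $[\overline{\Theta V}]_{-b,-a}$. Indeed, the two underlying maps $P,P'$ on random variables are adjoint for the form, and they do not increase the $L^2$ norm. The iterated Schwarz inequality gives
\[
\|(PF)^\wedge\|^2\leq\|F^\wedge\|^{2-2^{-k}}\,\|(P'P)^{2^k}F\|_{L^2}^{2^{-k}},
\]
and one lets $k\to\infty$. These operators do not change if $V$ and $[a,b]$ are translated together in time. Also,
\[
[V']_{b,c}[V]_{a,b}=[V'V]_{a,c},\qquad[1]_{a,b}=e^{-(b-a)H},
\]
where $H\geq0$ is the Hamiltonian.

Let $G$ be the connected affine group of $\R^d$, with left Haar measure $dg$. It acts on sources by $(gf)(x)=f(g^{-1}x)/\det g$. For the time dilation $D_\la(t,\bx)=(\la t,\bx)$ we write
\begin{equation}\label{fl}
f_\la(t,\bx)=(D_\la f)(t,\bx)=\la^{-1}f(t/\la,\bx),\qquad\la>0 .
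\end{equation}
For $f$ in $[a,b]$, define
\[
U_\la(f;a,b)=[e^{i\phi(f_\la)}]_{\la a,\la b}.
\]
Formally, this is the ordered exponential of $\int_a^b(-\la H+i\phi(f(t,\cdot)))dt$. The Wick rotation is the passage from $\la=1$ to $\la=i$. Let $\Cp=\{\re\la>0\}$.

\begin{stat}{Theorem}\label{hol}
For every source $f$ in $[a,b]$, the function $U_\la(f;a,b)$ extends holomorphically to $\Cp$, and its values are contractions. In particular, $Z(f_\la)=\langle\Omega,U_\la(f;a,b)\Omega\rangle$ has a holomorphic extension $Z_\la(f)$ with $|Z_\la(f)|\leq1$.
\end{stat}

\begin{prf}
After a translation and a real rescaling of $\la$, we may take $[a,b]=[0,1]$. Fix $\ve>0$. Let $f^j$ be the restriction of $f$ to $j/n\leq t<(j+1)/n$, and put
\[
U^{(n)}_\la=\prod_{j=0}^{n-1}e^{-(\la-\ve)H/n}\;U_\ve\big(f^j;\tfrac jn,\tfrac{j+1}n\big),
\]
with $j$ increasing from right to left. This is a holomorphic contraction for $\re\la>\ve$.

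For real $\la>\ve$, it equals $[e^{i\phi(f^{(n)})}]_{0,\la}$. Here $f^{(n)}$ is obtained by compressing each slice $f^j$ into the interval $[\la j/n,\la j/n+\ve/n]$. Thus $|f^{(n)}|\leq\ve^{-1}\|f\|_\infty$ and, for continuous $u$,
\[
\int f^{(n)}u\,dx=\int f(t,\bx)\,u(s_n(t),\bx)\,dx ,
\]
where $s_n(t)=\la j/n+\ve(t-j/n)$ on the $j$-th slice. Since $s_n(t)\to\la t$ uniformly, $f^{(n)}\wto f_\la$. By (\ref{cont}), $U^{(n)}_\la\to U_\la(f;0,1)$ strongly for real $\la>\ve$.

Vitali's theorem now gives strong convergence to a holomorphic contraction on $\re\la>\ve$. The extensions for different $\ve$ agree on the real axis, so they fit together on $\Cp$.
\end{prf}

The following identities hold for real $\la$, and therefore on $\Cp$:
\begin{align}
&U_\la(f+f';a,c)=U_\la(f';b,c)\,U_\la(f;a,b),\label{mult}\\
&U_{\la\tau}(f;a,b)=U_\la(f_\tau;\tau a,\tau b),\qquad\tau>0,\label{scal}\\
&U_\la(f;a,b)^*=U_{\bar\la}(-\theta f;-b,-a).\label{adj}
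\end{align}
By (\ref{cont}) and Vitali's theorem, $U_\la(f;a,b)$ is strongly continuous in $(f,a,b)$ for each $\la\in\Cp$.

Call $f$ {\it regular} if the strong limit
\begin{equation}\label{S}
S(f)=\lim_{\ve\downarrow0}e^{ibH}\,U_{i+\ve}(f;a,b)\,e^{-iaH}
\end{equation}
exists for the shortest interval $[a,b]$ in which $f$ lies. Since $U_\la(0;a,b)=e^{-\la(b-a)H}$, the limit then exists and is the same for all larger intervals. The contraction $S(f)$ is our definition of $T\exp i\phi(f)$. The causal generating function is $Z^c(f)=\langle\Omega,S(f)\Omega\rangle$.

A bounded holomorphic function with values in the operators on a separable Hilbert space has strong nontangential boundary values almost everywhere \cite[Ch.~V]{nf}. By (\ref{scal}), for {\it every} source $f$, the source $f_\tau$ is thus regular for almost all $\tau>0$, and
\begin{equation}\label{bv}
S(f_\tau)=e^{i\tau bH}\,U_{i\tau}(f;a,b)\,e^{-i\tau aH}.
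\end{equation}
By Fubini's theorem, $gf$ is regular for almost all $g\in G$. Since $Z_{\bar\la}(f)=\overline{Z_\la(-f)}$, the Poisson formula recovers the Euclidean state:
\begin{equation}\label{inv}
Z(f)=\frac1\pi\int_0^\infty\frac{Z^c(f_\tau)+\overline{Z^c(-f_\tau)}}{1+\tau^2}\,d\tau .
\end{equation}

Say that $f$ {\it precedes} $f'$ if they lie in $(-\infty,b]$ and $[b,\infty)$, respectively, for some $b$. If both are regular, then (\ref{mult}) shows that $f+f'$ is regular and
\begin{equation}\label{fact}
S(f+f')=S(f')S(f).
\end{equation}
By construction, a time translation of $f$ by $s$ turns $X=S(f)$ into $X(s)=e^{isH}Xe^{-isH}$. Spatial motions act unitarily on $\cH$, and $S$ is covariant under them as well.

\bigskip\bigskip

We turn to the relativistic properties of $S$. It is convenient to use the averages
\[
S_f[m]=\int_Gm(g)\,S(gf)\,dg,\qquad m\in C_c^\infty(G),
\]
which are defined for all sources. Call $S_f[m]$ localized in an open set $O$ if $\supp gf\subset O$ for all $g\in\supp m$. Let $\cN(O)$ be the weakly closed linear span of these operators.

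\begin{stat}{Lemma}\label{mem}
Let $f$ be a source. For almost all $\tau$, the operator $S(f_\tau)$ belongs to $\cN(O)$ for every open $O\supset\supp f_\tau$.
\end{stat}

\begin{prf}
For $w\in C_c^\infty(0,\infty)$, put $Q(g)=\int w(\tau)S(D_\tau gf)d\tau$. If $g_n\to g$, the matrix elements of $U_\la(g_nf;a,b)$, with a common interval $[a,b]$, converge boundedly on $\Cp$. Their boundary values then converge weak$^*$ in $L^\infty$, because the Poisson kernels are total in $L^1$. The exponentials in (\ref{bv}) are strongly continuous in $\tau$. Hence $Q$ is weakly continuous.

Now $\int m(g)Q(g)dg=S_f[m_w]$, where $m_w(g)=\int w(\tau)m(D_\tau^{-1}g)d\tau$. Let $m$ concentrate at the identity. We get $Q(1)\in\cN(O)$, provided that $\supp f_\tau\subset O$ for all $\tau\in\supp w$. Finally, let $w$ concentrate at a common Lebesgue point of the matrix elements of $S(f_\tau)$ in a fixed orthonormal basis.
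\end{prf}

For $f$ in $[a,0]$, put $\Psi_\la(f)=U_\la(f;a,0)\Omega$. This bounded holomorphic function equals $(e^{i\phi(f)})^\wedge$ at $\la=1$, and its boundary value at $i\tau$ is $S(f_\tau)\Omega$. Boundary uniqueness gives
\begin{equation}\label{uniq}
\psi\perp S(f_\tau)\Omega\ \mbox{ for almost all small }\tau\quad\Longrightarrow\quad\psi\perp(e^{i\phi(f)})^\wedge .
\end{equation}
Together with Lemma \ref{mem}, this shows that the vectors $S_f[m]\Omega$ are total in $\cH$.

We now regard $\R^d$ as the Minkowski space, and its connected Poincar\'e group as a subgroup of $G$.

\begin{stat}{Theorem}\label{cov}
There is a continuous unitary representation $\cU$ of the connected Poincar\'e group on $\cH$ which fixes $\Omega$, satisfies the spectrum condition and has the following properties.

(i) For every source $f$ and every Poincar\'e transformation $L$,
\[
\cU(L)S(gf)\,\cU(L)^{-1}=S(Lgf)\quad\mbox{for almost all }g\in G.
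\]

(ii) For any sources $f,f'$, we have $S(gf+g'f')=S(g'f')S(gf)$ for almost all pairs $(g,g')$ such that some spacelike hyperplane has $\supp gf$ strictly in its past and $\supp g'f'$ strictly in its future.
\end{stat}

\begin{prf}
Put $(hm)(g)=m(h^{-1}g)$ for $h\in G$. For $K$ in the Lie algebra of $G$, let $Km$ be the derivative of $e^{sK}m$ at $s=0$, extended complex linearly in $K$. Fix two sources $f,f'$ and define
\[
J(K)=\langle S_{f'}[Km']\Omega,S_f[m]\Omega\rangle+\langle S_{f'}[m']\Omega,S_f[Km]\Omega\rangle .
\]
We claim that $J(K)=0$ for all $m,m'$ and all Poincar\'e generators $K$. For translations and spatial rotations this follows from the covariance already noted.

Consider the linear maps $Ax=(0,t,0,\dots,0)$ and $Bx=(x^1,0,\dots,0)$. Then $R_s=e^{s(A-B)}$ is a Euclidean rotation, while $A+B$ generates a boost. We have
\[
D_\la^{-1}R_sD_\la=e^{sK_\la},\qquad K_\la=\la A-\la^{-1}B .
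\]
Suppose first that $gf$ and $g'f'$ are supported in $t<0$ for all $g\in\supp m$ and $g'\in\supp m'$. For real $\la,\mu>0$ and small $s$, the relation $\theta R_{-s}=R_s\theta$ gives
\[
\langle\Psi_\mu(e^{-sK_\mu}g'f'),\Psi_\la(e^{sK_\la}gf)\rangle=Z\big(R_s(D_\la gf-\theta D_\mu g'f')\big).
\]
By (E), this does not depend on $s$. Put $\Psi_\la[m]=\int m(g)\Psi_\la(gf)dg$, and define $\Psi'_\mu[m']$ in the same way from $f'$. Averaging and differentiating at $s=0$, we obtain
\[
\langle\Psi'_\mu[m'],\Psi_\la[K_\la m]\rangle=\langle\Psi'_\mu[K_\mu m'],\Psi_\la[m]\rangle .
\]
Both sides are holomorphic in $\la$ and antiholomorphic in $\mu$, so the equality holds on $\Cp\times\Cp$. Take $\la=\mu=i+\ve$ and let $\ve\downarrow0$. By dominated convergence, $\Psi_\la[m]\to S_f[m]\Omega$ in norm. Since $K_i=i(A+B)$, the limit is $J(A+B)=0$.

General supports can be moved into $t<0$ by a time translation. Conjugation by this translation changes $A+B$ only by a translation generator. The other boosts are treated in the same way, and the claim follows.

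Thus $\cU(L)S_f[m]\Omega=S_f[Lm]\Omega$ preserves scalar products on a total set. It defines a continuous unitary representation which fixes $\Omega$ and has time generator $H$. Lorentz covariance and $H\geq0$ give the spectrum condition. Since $m$ is arbitrary,
\begin{equation}\label{vec}
\cU(L)S(gf)\Omega=S(Lgf)\Omega\quad\mbox{for almost all }g.
\end{equation}

To prove (i), put $\Gamma(g)=\cU(L)S(gf)-S(Lgf)\,\cU(L)$. For each $h\in G$, apply (\ref{vec}) to the sources $f+hf'$ and $hf'$, and write $g'=gh$. By (\ref{fact}) and Fubini's theorem, $\Gamma(g)S(g'f')\Omega=0$ for almost all $(g,g')$ such that $g'f'$ precedes $gf$ and $Lg'f'$ precedes $Lgf$. Both orderings hold once $g'f'$ is moved far enough into the past. Hence
\[
\Big(\int m(g)\Gamma(g)dg\Big)e^{-isH}S_{f'}[m']\Omega=0
\]
for all large $s$. Since $H\geq0$, this holds for all $s$ by analyticity. Taking $s=0$ and using totality, we get $\Gamma(g)=0$ almost everywhere.

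For (ii), choose $L$ from a fixed countable dense set so that $Lgf$ precedes $Lg'f'$. Apply (\ref{fact}) to these two sources, and transform back by (i), used for $f$, $hf'$ and $f+hf'$ as above.
\end{prf}

Let $O_1,O_2$ be spacelike separated open double cones. Compact subsets of them lie in smaller closed double cones. The top vertex of either one is spacelike to the bottom vertex of the other, so the two can be separated by spacelike hyperplanes in both orders. By Theorem \ref{cov}(ii),
\begin{equation}\label{comm}
[\cN(O_1),\cN(O_2)]=0 .
\end{equation}
Since $S(f)$ is not known to be unitary, this does not yet give commutativity with the adjoints. By (\ref{adj}), the adjoints are boundary values on the negative imaginary half-axis. The next lemma carries commutativity from one half-axis to the other.

\begin{stat}{Lemma}\label{star}
There is an absolute constant $c\in(0,1)$ with the following property. Let $f$ lie in $[-1,1]$, put $\check f=-\theta f$, and let $X$ be a bounded operator. Suppose that, for almost all $\tau\in(0,R)$, the operator $S(\check f_\tau)$ commutes with $X(s)$ for all $|s|\leq R$. Then $X$ commutes with $S(f_\tau)^*$ whenever $\tau<cR$ and $f_\tau$ is regular.
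\end{stat}

\begin{prf}
Assume $\|X\|\leq1$. For $\ell>0$, define the entire function
\[
Y(z)=\frac1{\sqrt\pi\,\ell}\int e^{-(s-z)^2/\ell^2}X(s)\,ds,\qquad\|Y(z)\|\leq e^{({\rm Im}\,z)^2/\ell^2}.
\]
With $U_\la=U_\la(\check f;-1,1)$, put
\[
F(\la)=U_\la Y(-i\la)-Y(i\la)U_\la .
\]
On the half-disc $\{|\la|<R\}\cap\Cp$, we have $\|F(\la)\|\leq2e^{R\,\re\la/\ell^2}$. By (\ref{bv}), for almost all $\tau\in(0,R)$,
\[
F(i\tau)=e^{-i\tau H}\,[S(\check f_\tau),Y(0)]\,e^{-i\tau H}.
\]
Only $|s|>R$ contributes to this commutator, so $\|F(i\tau)\|\leq2e^{-R^2/\ell^2}$.

Let $\omega$ be the harmonic measure of the segment $i(0,1)$ in the unit half-disc. The two-constants theorem, applied to the matrix elements of $e^{-R\la/\ell^2}F(\la)$, gives
\begin{equation}\label{two}
\|F(\la)\|\leq2\exp\big(\ell^{-2}[R\,\re\la-R^2\omega(\la/R)]\big).
\end{equation}
We have $\omega\geq\omega_0-\omega_1$. Here $\omega_0$ is the harmonic measure of $i(0,1)$ in $\Cp$, and $\omega_1$ is that of the semicircle in the half-disc. By Schwarz reflection, $\omega_1(z)\leq C\,\re z$ for $|z|\leq1/2$. By the Poisson formula, $\omega_0(x-iy)/x\to1/(\pi y(1+y))$ as $x\downarrow0$, for $y>0$. So we can fix $c$ such that, for each $y\in(0,c)$, we have $\omega(x-iy)\geq2x$ for all small $x$.

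Let $\tau<cR$, let $f_\tau$ be regular, and take $\la=(\ve-i)\tau$ and $\ell=\ve^{2/3}$. For small $\ve$, (\ref{two}) gives
\[
\|F(\la)\|\leq2\exp(-R\tau\ve^{-1/3}),
\]
which tends to $0$ with $\ve$. On the other hand, by (\ref{adj}), $U_\la$ tends weakly to $e^{i\tau H}S(f_\tau)^*e^{i\tau H}$. Since $\ve/\ell\to0$, the operators $Y(\pm i\la)$ tend strongly to $X(\pm\tau)$, and the same holds for their adjoints. Therefore $F(\la)$ tends weakly to $e^{i\tau H}[S(f_\tau)^*,X]e^{i\tau H}$, which must vanish.
\end{prf}

Let $\cA(O)$ be the von Neumann algebra generated by $\cN(O)$.

\begin{stat}{Theorem}\label{net}
The algebras $\cA(O)$, indexed by double cones, form a Haag--Kastler net. They increase with $O$, they are covariant under $\cU$, and they commute for spacelike separated double cones. The vector $\Omega$ is cyclic and separating for each of them.
\end{stat}

\begin{prf}
Isotony is clear, and covariance follows from Theorem \ref{cov}(i).

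For locality, let $X$ be an average localized in $O_1$, and let $\supp f\subset O_2$. Choose $R>0$ so that $X(s)$ is localized in $O_1$ for $|s|\leq R$, and so that the time translates of $\supp f_\tau$ by at most $2R$ stay in $O_2$ for $\tau$ near $1$.

Cut $f$ into finitely many time slices $f^j$ of thickness $2\delta<cR$, centred at times $t_j$. Then $f^j_\tau$ is the translate by $\tau t_j$ of $k_{\delta\tau}$, where $k$ is a source in $[-1,1]$ that does not depend on $\tau$. For $\sigma<R$, the same translate of $\check k_\sigma$ is supported in $O_2$. By Lemma \ref{mem} and (\ref{comm}), Lemma \ref{star} applies to $k$ and $X(-\tau t_j)$. Hence $X$ commutes with $S(f^j_\tau)^*$ whenever $\tau$ is near $1$ and $f^j_\tau$ is regular. By (\ref{fact}), $X$ commutes with $S(f_\tau)^*$ for almost all $\tau$ near $1$.

This holds for every source supported in $O_2$. So, for any source $f$, the set of $g$ with $\supp gf\subset O_2$ and $[X,S(gf)^*]\neq0$ meets each orbit $\{D_\tau g\}$ in a null set. It is therefore null. Thus $\cN(O_1)$ commutes with $\cN(O_2)^*$, which together with (\ref{comm}) proves locality.

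Now let $\psi\perp\cA(O)\Omega$, and take a double cone $O_0$ with closure in $O$. By the usual Reeh--Schlieder argument from the spectrum condition, $\psi\perp X_1\cdots X_n\Omega$ whenever each $X_j$ belongs to a translate of $\cA(O_0)$.

Fix $r>0$ much smaller than the size of $O_0$. Call a source narrow if it consists of finitely many consecutive time slices, each of spatial diameter at most $r$. If $f$ is narrow and $\tau$ is small, each slice of $f_\tau$ fits in a translate of $O_0$. By Lemma \ref{mem}, (\ref{fact}) and (\ref{uniq}), $\psi\perp(e^{i\phi(f)})^\wedge$ for all narrow $f$ in $(-\infty,0]$.

Every source $f$ in $(-\infty,0]$ is a limit, in the sense of $\wto$, of such narrow sources. To see this, write $f=f^1+\dots+f^N$ with terms of spatial diameter at most $r$. On each slice $j/n\leq t<(j+1)/n$, replace $f$ by $Nf^\alpha$ with $\alpha\equiv j\pmod N$, and let $n\to\infty$. By (\ref{cont}) and totality, $\psi=0$. So $\Omega$ is cyclic, and by locality it is separating.
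\end{prf}

\bigskip\bigskip

We return to the confinement hypothesis of \cite{sard}. A state obeying (E), (R) and (C) may have no Green's functions at all. It nevertheless has a local counterpart in the Minkowski space, from which it is recovered by (\ref{inv}). So a lack of Green's functions does not by itself make a field unobservable.

A violation of positivity, often taken as a sign of confinement \cite{avs}, does obstruct the rotation. Let $Z$ obey (E), but not necessarily (R) or (C). Suppose that it has finite second moments and covariance
\[
C(f,f)=\int|\hat f(p)|^2D(p^2)\,\frac{d^dp}{(2\pi)^d},
\]
where $D$ is continuous on $(0,\infty)$.

\begin{stat}{Theorem}\label{conv}
Suppose that, for every smooth source $f$, the function $Z(f_\la)$ has a holomorphic extension $Z_\la(f)$ to $\Cp$ with $|Z_\la(f)|\leq1$. Then
\begin{equation}\label{KL}
D(p^2)=c_0+\int_{[0,\infty)}\frac{d\rho(m)}{p^2+m^2},\qquad c_0\geq0,\quad\rho\geq0 .
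\end{equation}
For a centred Gaussian state, (\ref{KL}) is also sufficient.
\end{stat}

\begin{prf}
Let $\mathcal P$ be the class of functions on $(0,\infty)$ which extend holomorphically to $\Cp$ with nonnegative real part. It is closed under finite pointwise limits, by Vitali's theorem applied to $1/(1+h)$, $h\in\mathcal P$.

The mean $\E\phi(f_\la)$ does not depend on $\la$. The functions
\[
2\kappa^{-2}\big(1-e^{-i\kappa\E\phi(f)}Z_\la(\kappa f)\big)
\]
belong to $\mathcal P$ and tend to $C(f_\la,f_\la)$ as $\kappa\to0$. Take $f=R^{-d/2}u(x/R)\cos t$, where $u$ is a smooth source with $\int u^2=2$. As $R\to\infty$,
\[
C(f_\la,f_\la)=\int|\hat f(p)|^2\,\la^{-1}D(p_0^2/\la^2+{\bf p}^2)\frac{d^dp}{(2\pi)^d}\longrightarrow\la^{-1}D(\la^{-2}).
\]
Hence $zD(z^2)$ is in $\mathcal P$. It is real for $z>0$, so its Herglotz representation is $c_0z+\int z(z^2+m^2)^{-1}d\rho(m)$. This is (\ref{KL}).

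Conversely, (\ref{KL}) gives
\[
\la^{-1}D(p_0^2/\la^2+{\bf p}^2)=\frac{c_0}\la+\int\frac{d\rho(m)}{p_0^2/\la+\la({\bf p}^2+m^2)} .
\]
This is holomorphic on $\Cp$, has nonnegative real part, and is bounded locally in $\la$ by a multiple of $D(p^2)$. So $\exp(-C(f_\la,f_\la)/2)$ has the required extension.
\end{prf}

For instance, no such state with Gribov's propagator $p^2/(p^4+\gamma^4)$, Gaussian or not, has a Wick rotation bounded by 1, because this propagator is not decreasing. For the free field, the last formula at $\la=i$ gives
\[
Z^c(f)=\exp\Big(-\frac12\int\frac{i\,|\hat f(p)|^2}{p_0^2-{\bf p}^2-m^2+i0}\,\frac{d^dp}{(2\pi)^d}\Big),
\]
with the Feynman propagator.

\bigskip\bigskip

\noindent{\bf Appendix}

\bigskip

We relate $Z^c$ to the causal Green's functions. Let $Z$ obey (E), (R) and (C) and have all moments. For a smooth source $f$, put $M(p)=\sup_{1\leq s\leq2}\|\phi(f_s)\|_{L^p}$. Let $\eta(\la)$ be the harmonic measure of $[1,2]$ in $\Cp\setminus[1,2]$. By Hopf's lemma, $\eta(i+\ve)\geq c_1\ve$ for small $\ve$, with $c_1>0$.

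\begin{stat}{Theorem}\label{mom}
For $\la\in\Cp$, the function $Z_\la(\kappa f)$ is smooth in $\kappa\in\R$, and
\[
|\partial_\kappa^nZ_\la(\kappa f)|\leq C_n\Big(1+M\big((n+1)/\eta(\la)\big)\Big)^n,\qquad n\geq1,
\]
where $C_n$ depends only on $n$.
\end{stat}

\begin{prf}
Take a smooth dyadic partition of unity $\sum_{k\geq0}\chi_k=1$ on $\R$, with $\chi_k$ supported in $2^{k-1}\leq|u|\leq2^{k+1}$ for $k\geq1$. Then $u^n\chi_k(u)=\int w_{k,n}(y)e^{iyu}dy$ with $\|w_{k,n}\|_{L^1}\leq C_n2^{kn}$. The function
\[
F_{k,n}(\la,\kappa)=\int w_{k,n}(y)\,Z_\la((\kappa+y)f)\,dy
\]
is holomorphic in $\la$ and bounded by $C_n2^{kn}$. Also $\partial_\kappa^nF_{k,0}=i^nF_{k,n}$.

For $s\in[1,2]$ and $\xi=\phi(f_s)$, we have $F_{k,n}(s,\kappa)=\E\,\xi^n\chi_k(\xi)e^{i\kappa\xi}$. For $k\geq1$, Chebyshev's inequality bounds this by $C_n2^{kn}(2^{1-k}M(p))^p$. Take $p=(n+1)/\eta(\la)$. The two-constants theorem gives
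\[
|F_{k,n}(\la,\kappa)|\leq C_n2^{kn}\min\big\{1,(2^{1-k}M(p))^{n+1}\big\}.
\]
So $\sum_kF_{k,n}$ converges, locally uniformly in $\la$ and uniformly in $\kappa$. For $n\geq1$ the sum obeys the stated bound. For $n=0$ it equals $Z_\la(\kappa f)$, since it does so for real $\la$.
\end{prf}

Thus the $n$-point function at distance $\ve$ from real time is controlled by a single Euclidean moment, of order proportional to $n/\ve$.

Suppose in particular that $\|\phi(f)\|_{L^p}\leq p^\beta|f|$ for some $\beta$ and some Schwartz norm $|\cdot|$. By polarization and the kernel theorem, the continuation of $\E\,\phi(f_\la)^n$ is a tempered distribution $W_n^\la$, of size $O(\ve^{-n\beta})$ at $\la=i+\ve$. The operator $\la\partial_\la$ acts on it as a differential operator on test functions, so all its $\la$-derivatives are also $O(\ve^{-n\beta})$. Repeated integration shows that the limit $W_n^c=\lim_{\ve\downarrow0}W_n^{i+\ve}$ exists.

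The same argument applies to $\partial_\kappa^n\int m(g)Z_\la(\kappa gf)dg$, uniformly in $\kappa$, with $\la\partial_\la$ now acting on $m$. Therefore $\int m(g)Z^c(\kappa gf)dg$ is smooth in $\kappa$, and its $n$-th derivative at $0$ is $i^n\int m(g)W_n^c((gf)^{\otimes n})dg$. The existence of causal Green's functions under growth conditions of this type is due to Eckmann and Epstein \cite{ee}. Here they appear as the Taylor coefficients of $Z^c$, which itself needs no such condition.

\end{document}
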